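\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\G{{\mathsf G}}
\def\sR{{\mathsf R}}
\def\sL{{\mathsf L}}
\def\A{{\mathbb A}}
\def\Q{{\mathbb Q}}
\def\cL{{\mathcal L}}
\def\cF{{\mathcal F}}
\def\cS{{\mathcal S}}
\def\cD{{\mathcal D}}
\def\fd{{\mathfrak d}}
\def\fb{{\mathfrak b}}
\def\fB{{\mathfrak B}}
\def\fX{{\mathfrak X}}
\def\eps{\epsilon}
\def\al{\alpha}
\def\la{\lambda}
\def\rk{\operatorname{rk}}
\def\vol{\operatorname{vol}}
\def\Sym{\operatorname{Sym}}
\def\Res{\operatorname{Res}}
\def\End{\operatorname{End}}
\def\Gal{\operatorname{Gal}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\PGL{{\rm PGL}}
\def\PGSp{{\rm PGSp}}
\def\PGO{{\rm PGO}}

\title[Algebraic points]{Algebraic points on compactifications of semi-simple groups}
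\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Manin's asymptotic formula for wonderful compactifications of adjoint semi-simple groups from rational points to algebraic points of degree $d$, with a power saving. For every group of rank $\gg(\log d)^2$ the formula holds on a Zariski open subset of the symmetric power. For $\PGL_n$ and $\PGSp_n$ we determine exactly the degrees in which it holds with no points removed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a number field $F$, a semi-simple $F$-group $\G$ of adjoint type and its wonderful compactification $X$. Let $\cL$ be a big line bundle $L$ on $X$ with a smooth adelic metric, and let $H_K$ be the resulting height relative to a finite extension $K/F$. By the theorem of Shalika, Takloo-Bighash and Tschinkel \cite{STT},
\begin{equation}\label{eq:stt}
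N_K(B):=\#\{x\in\G(K)\mid H_K(x)\le B\}\sim c_KB^a\log(B)^{b(K)-1},
\end{equation}
where $a$ and $b(K)$ are Manin's invariants of $(X_K,L)$ and $c_K>0$. For $L=-K_X$, the number $c_K$ is Peyre's constant \cite{Pe}.

We let the field vary with the point. Write $\cF_d$ for the set of extensions $K\subset\bar F$ of degree $d$ over $F$. The $d$ conjugates of a point $x\in\G(K)$, $K\in\cF_d$, form a cycle $[x]\in(\Sym^d\G)(F)$. For a closed subset $Y\subset\Sym^d\G$ put
$$
N_d(Y,B):=\#\{x\in\G(\bar F)\mid [F(x):F]=d,\ [x]\notin Y,\ H_{F(x)}(x)\le B\}.
$$

\begin{theo}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $d\ge1$ and assume that the absolute rank of $\G$ is at least $C(\log d)^2$. Then there is a proper closed subset $Y\subset\Sym^d\G$, empty if $d=1$, such that for every $\cL$ as above and some $\delta>0$,
\begin{equation}\label{eq:main}
N_d(Y,B)=B^aP(\log B)+O(B^{a-\delta}).
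\end{equation}
In this formula
\begin{itemize}
\item $a$ is the least real number for which $aL+K_X$ is effective;
\item $P$ is a polynomial of degree $b-1$, with $b=\max_{K\in\cF_d}b(K)$;
\item if $L=-K_X$, or if $\G$ is $F$-simple, the leading coefficient of $P$ is the convergent sum of the $c_K$ over all $K\in\cF_d$ with $b(K)=b$.
\end{itemize}
\end{theo}

The group may be any form, for example an anisotropic one. By partial summation, the corresponding height zeta function extends to $\Re(s)>a-\delta$, with a single pole, of order $b$, at $s=a$. Thus the main theorem of \cite{STT} is the case $d=1$, and for each $d$ only finitely many root systems are excluded. For a concrete instance, take a faithful absolutely irreducible representation of $\G$ of dimension $N$ and pull back the Euclidean height on $\mathbb P^{N^2-1}$.

An exceptional set is in general necessary, since points of large degree accumulate on root subgroups. For two series of groups we find the exact degree at which these points begin to affect \eqref{eq:main}. Consider the split groups below, where $n$ is the dimension of the standard projective representation:
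$$
\begin{array}{c|ccc}
\G&\PGL_n\ (n\ge2)&\PGSp_n\ (n\ge4)&\PGO_n^+\ (n\ge7)\\ \hline
\nu&2n-1&n&n-2
\end{array}
$$

\begin{theo}\label{thm:sharp}
For these groups and $d<\nu$, formula \eqref{eq:main} holds for every $\cL$ with $Y=\emptyset$ and $P=\sum_{K\in\cF_d}P_K$, where $P_K$ is as in Theorem~\ref{thm:unif}.

For $\PGL_n$ and $\PGSp_n$ this range is optimal. If $L=-K_X$ and $d\ge\nu$, the preceding assertion is false, and
$$
B^{(d+1)/(\nu+1)}\ll N_d(\emptyset,B)\ll B^{(d+2)/(\nu+1)+\eps}\qquad(B\to\infty).
$$
\end{theo}

Both results use a form of \eqref{eq:stt} whose error term does not depend on the field.

\begin{theo}\label{thm:unif}
For all $\G$, $\cL$ and $d$ there are polynomials $P_K$ of degree $b(K)-1$ such that
$$
N_K(B)=B^aP_K(\log B)+O(B^{a-\delta})\qquad(K\in\cF_d,\ B\ge1),
$$
with $\delta>0$ and the implied constant independent of $K$.
\end{theo}

To sum over $K$ one has to save a large power of the discriminant $\fd_K$. In the spectral expansion, automorphic characters give such a saving through the covolume of $\G(K)$. The remaining spectrum saves a power of the height, with exponent of order $1/\rk\G$ if $\G$ is simple. We convert this into a power of $\fd_K$ by showing that a general point has anticanonical height $\gg\fd_K^{c\dim\G}$. Theorem~\ref{thm:sharp} must also account for the special points, and there we use the geometry of numbers.

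The counting problem goes back to \cite{FMT} and \cite{BM}. Gorodnik, Maucourant and Oh \cite{GMO} reproved \eqref{eq:stt} by adelic mixing, with a power saving for simple groups. Our use of operator norms follows their work and \cite{GN}. Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} have recently treated arbitrary smooth equivariant compactifications of semi-simple groups. In all these papers the field is fixed. Points of degree $d$ were counted on $\mathbb P^1$ by Masser and Vaaler \cite{MV}, and on $\mathbb P^N$, in various ranges, by Schmidt \cite{Sc1}, Gao \cite{Ga}, Widmer \cite{Wi} and Guignard \cite{Gu}. Theorem~\ref{thm:sharp} is the counterpart of Gao's range $d<N$ over $\Q$. For the relation with symmetric powers and exceptional sets see \cite{LR} and \cite{ESZ}.

We do not obtain Theorem~\ref{thm:main} for all pairs $(\G,d)$. For split $\G$ and $L=-K_X$, the Brauer--Siegel theorem gives $c_K=\fd_K^{-\dim\G/2+o(1)}$. The conclusion for one such $\G$ and all $d$ would therefore imply the uniform exponent conjecture for the number of number fields (see \cite{LO}). We also leave open the optimal range in Theorem~\ref{thm:sharp} for groups other than $\PGL_n$ and $\PGSp_n$.

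The text has two parts. The first is automorphic: Sections~\ref{sect:char} and~\ref{sect:matrix} contain the estimates that are uniform in $K$, and Section~\ref{sect:zeta} deduces Theorem~\ref{thm:unif}. The second bounds the contribution of fields of large discriminant, for general points in Section~\ref{sect:disc} and for all points of classical groups in Sections~\ref{sect:boxes} and~\ref{sect:classical}. The summation is carried out in Section~\ref{sect:manin}.

\part{Automorphic forms over varying number fields}

\section{Algebraic groups and heights}

\subsection{Notation}
For a number field $K$, let $\fd_K$ be the absolute value of its discriminant and $\A_K$ its ring of adeles. The absolute value $|\cdot|_w$ is the module of $K_w$, and $q_w$ is the order of the residue field. We write $\rk$ for the absolute rank, $[\G]=\G(K)\backslash\G(\A_K)$, and $\sR$ for the right regular representation on $\sL^2([\G])$.

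Implied constants may depend on $F,\G,\cL,d,\eps$ and on fixed auxiliary choices, but \emph{never on $K\in\cF_d$}. The same applies to the small exponent $\delta>0$, which may decrease from one occurrence to the next.

A smooth adelic metric is a family of Galois invariant metrics on $L$ over the $X(\bar F_v)$, given by an integral model for almost all $v$. Its restriction to $X(k)$ is required to be smooth for every finite extension $k/F_v$; at finite places this means locally constant.

We recall the geometry from \cite{DP} and \cite[\S5]{STT}. The boundary components $D_\al$ of $X_{\bar F}$ are indexed by the set $\Delta$ of simple roots, and $D_\al\mapsto\al$ identifies rational divisor classes with rational weights. Write $2\rho=\sum\kappa_\al\al$ for the sum of the positive roots. Then $-K_X$ corresponds to $\sum(\kappa_\al+1)\al$, and $L$ to a weight $\la=\sum l_\al\al$ with all $l_\al>0$. We have $a=\max_\al(\kappa_\al+1)/l_\al$. Call $\al$ \emph{critical} if it attains this maximum. Then $b(K)$ is the number of $\Gal(\bar F/K)$-orbits of critical roots.

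\subsection{Families of fields}
Fix a finite Galois extension $E/F$ splitting $\G$. Fix a finite set $S$ of places of $F$, containing the infinite ones, outside which $E$ is unramified and $\G$, $X$, $\cL$ have good models.

A local field of characteristic zero has finitely many extensions of bounded degree. Hence $\cF_d$ is a finite union of families in which $F':=K\cap E$ and the $F'\otimes_FF_v$-algebras $K\otimes_FF_v$, $v\in S$, are fixed. We work in one family at a time. The simple factors $\G_j$ of $\G_K$ then come from $F'$. For a set $I$ of indices put $\G_I=\prod_{j\in I}\G_j$, with compactification $X_I$.

\subsection{Local heights}
For each place $w$ of $K$ choose a good maximal compact subgroup $U_w\subset\G(K_w)$ and a Haar measure, with $\vol(U_w)=1$ for finite $w$. These choices are products over the simple factors. For $w\mid S$ they depend only on the family, and for $w\nmid S$ the group $U_w$ is the hyperspecial group of integral points. Put $U=\prod_wU_w$.

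In the Cartan decomposition $\G(K_w)=U_wT_w^+\Omega_wU_w$, the set $T^+_w$ is a positive chamber of a maximal split torus and $\Omega_w$ is finite. For a Galois invariant real weight $\mu$ put
$$
H_{\mu,w}(ut\omega u')=|\mu(t)|_w,\qquad H_\mu=\prod_wH_{\mu,w}.
$$
We abbreviate
$$
H_\partial=H_{\sum_{\al\in\Delta}\al},\qquad H_0=H_{2\rho}H_\partial,\qquad M_j=H_{2\rho_j}^{1/r_j},\qquad M_I=\prod_{j\in I}M_j,
$$
where $2\rho_j$ is the sum of the positive roots of $\G_j$ and $r_j$ is the rank of a geometric simple factor of $\G_j$. So $H_0$ is an anticanonical height. The following facts are standard (see \cite[\S6]{STT} and \cite[\S2]{GMO}).

\begin{enumerate}
\item[(H1)] The function $H_{\mu,w}$ is comparable with a local height of the boundary divisor corresponding to $\mu$. The height $H_K$ extends to a function $H=\prod H_w$ on $\G(\A_K)$, with $H_w=H_{\la,w}$ for $w\nmid S$ and $H_w\asymp H_{\la,w}$ for $w\mid S$. It is bi-invariant under a compact open subgroup of the finite adeles. At infinite places, each left or right derivative of $\log H_w$ of positive order, mixed ones included, is bounded.
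\item[(H2)] In Cartan coordinates the Haar measure is $\ll H_{2\rho,w}(t)\,dt$.
\item[(H3)] For $w\nmid S$ the set $\Omega_w$ is trivial and $T_w^+$ is the free commutative monoid on elements $t_\vartheta$, indexed by the Frobenius orbits $\vartheta\subset\Delta$. Here $|\al(t_\vartheta)|_w$ is $q_w$ for $\al\in\vartheta$ and $1$ for the other simple roots. Moreover, $\vol(U_wtU_w)=H_{2\rho,w}(t)(1+O(q_w^{-1}))$.
\end{enumerate}
In particular, $H_{2\rho,w}^{-1}H_{\partial,w}^{-u}$ is integrable for every $u>0$, and
\begin{equation}\label{eq:vol}
H^a\gg H_0,\qquad\int_{\G(\A_K)}H_0(g)^{-1-\eps}\,dg\ll1.
\end{equation}

\subsection{Test functions}
Choose a symmetric, relatively compact neighborhood $V=V_\infty\times V_f$ of the identity, again a product over the simple factors. Here $V_f\subset U$ is a compact open subgroup which leaves $H$ bi-invariant and contains $U_w$ for $w\nmid S$. The components above $S$ depend only on the family. Translation by $V$ changes all our heights by bounded factors.

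By Northcott's theorem, the union over all $K$ of the sets $\G(K)\cap V^2$ is finite. Shrinking $V_\infty$, we may assume that $\G(K)\cap V^2=\{1\}$ for all $K$. For real $\varphi$ supported in $V$, the function $\varphi^\sharp(g)=\sum_{\gamma\in\G(K)}\varphi(\gamma g)$ then has the same $\sL^2$-norm as $\varphi$. Unfolding gives
\begin{equation}\label{eq:unfold}
\langle\sR(f)\varphi_2^\sharp,\varphi_1^\sharp\rangle=\sum_{\gamma\in\G(K)}\iint\varphi_1(x)f(x^{-1}\gamma y)\varphi_2(y)\,dx\,dy.
\end{equation}

\section{Automorphic characters}\label{sect:char}

Let $\fX_j$ be the group of automorphic characters of $\G_j(\A_K)$ that are trivial on $U_w$ for all $w\nmid S$. Put $u_\al=l_\al s-\kappa_\al$, and let $K_\al\supset K$ be the field of definition of $\al$.

We use the construction of \cite[\S2]{STT}. For each Galois orbit of simple roots $\al$ of $\G_j$ it gives a homomorphism $\chi\mapsto\chi_\al$ from $\fX_j$ to the Hecke characters of $K_\al$ unramified outside $S$. The places of $K_\al$ above $w\nmid S$ correspond to the Frobenius orbits $\vartheta$ in the Galois orbit of $\al$. The Euler factor of $L(u,\chi_\al)$ at such a place is $(1-\chi(t_\vartheta)q_w^{-|\vartheta|u})^{-1}$. All these characters are killed by the order of the center of the simply-connected cover.

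\begin{lem}\label{lem:char}
\begin{enumerate}
\item We have
$$
A_j:=\frac{\#\fX_j}{\vol([\G_j])}\ll\fd_K^{-(\dim\G_j-\rk\G_j)/2+\eps}\ll\fd_K^{-\rk\G_j/2}.
$$
\item For $\chi\in\fX_j$, the integral $\mathcal J_j(s,\chi)$ of $H^{-s}\chi$ over the adeles of $\G_j$ away from $S$ equals $\prod_\al L^S(u_\al,\chi_\al)$, with one $\al$ from each Galois orbit, times a function which is holomorphic and $O(1)$ where all $\Re(u_\al)>3/4$.
\end{enumerate}
\end{lem}

\begin{proof}
If all $\chi_\al$ are trivial, then $\chi$ is trivial at every $w\nmid S$, by (H3). So $\chi=1$, by weak approximation for adjoint groups. The $\chi_\al$ have bounded order, and the completions of $K_\al$ above $S$ lie in a finite list. Hence their conductors are bounded. Since $\fd_{K_\al}\ll\fd_K^{[K_\al:K]}$, the usual bound for class numbers gives $\#\fX_j\ll\fd_K^{\rk\G_j/2+\eps}$.

The Tamagawa number of an adjoint group is the order of its Picard group, by \cite{Sa} and Weil's conjecture (a theorem of Langlands, Lai, Kottwitz and Chernousov). In particular it is at least $1$. A gauge form over $F'$ gives $U_w$ the volume $1+O(q_w^{-2})$ at the good places. Thus the Tamagawa measure is $\asymp\fd_K^{-\dim\G_j/2}$ times ours, and $\vol([\G_j])\gg\fd_K^{\dim\G_j/2}$. As $\dim\G_j\ge3\rk\G_j$, this proves (1).

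By (H3), the local integral at $w\nmid S$ is
$$
\prod_\vartheta(1-\chi(t_\vartheta)q_w^{-|\vartheta|u_\vartheta})^{-1}+O(q_w^{-7/4}),
$$
where $u_\vartheta=u_\al$ for $\al\in\vartheta$. This proves (2).
\end{proof}

\section{Bounds for matrix coefficients}\label{sect:matrix}

Let $\sL^2_0([\G_j])$ be the orthogonal complement of the automorphic characters. Let $\xi_{j,w}(g)$ be the supremum of $|\langle\sR(g)\phi,\phi'\rangle|$ over $U_w$-fixed vectors $\phi,\phi'$ of norm at most $1$ in this space. Operators at distinct places commute. So the same supremum for vectors fixed by several $U_w$, and $g$ supported at those places, is at most the product of the $\xi_{j,w}(g_w)$.

\begin{prop}\label{prop:gap}
There is an absolute constant $c_0\in(0,1)$ such that
$$
\int_{\G_j(K_w)}\xi_{j,w}(g)M_j(g)^{c_0}H_0(g)^{-1}\,dg
$$
is $O(1)$ for $w\mid S$ and at most $1+O(q_w^{-1-\delta})$ for $w\nmid S$.
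\end{prop}

It is essential that $c_0$ does not depend on $\G$. Write $\G_j=\Res_{k_0/K}\G'$ with $\G'$ absolutely simple of rank $r$, and let $\G^{sc}$ be the simply-connected cover of $\G'$. It suffices to treat one completion $k$ of $k_0$ at a time, and we drop the indices $j,w$. If $\G'$ is isotropic over $k$, strong approximation shows that $\sL^2_0$ has no nonzero $\G^{sc}(k)$-fixed vector. We use three known results.

\begin{thm}\label{thm:inputs}
\begin{enumerate}
\item \cite[Theorem 1.1]{Oh} Consider an almost simple group of $k$-rank at least $2$, and a set $\cS$ of pairwise strongly orthogonal positive non-multipliable roots. In a unitary representation with no nonzero vector fixed by the simply-connected cover, the matrix coefficients of $U$-finite unit vectors at $t\omega$ are
\begin{equation}\label{eq:oh}
\ll\prod_{\al\in\cS}|\al(t)|^{-1/5}.
\end{equation}
The constant depends only on the local group and on the dimensions of the $U$-spans of the vectors. For vectors fixed by a hyperspecial $U$ it depends only on the rank.
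\item (Jacquet--Langlands, \cite{GJ}, \cite{CHH}) For a form of $\SL_2$ or $\PGL_2$ over any number field, split at a given finite place, the same holds for those representations without such vectors that are weakly contained in the automorphic spectrum.
\item \cite{BS}, \cite{CU} If $\mathsf J\subset\G^{sc}$ is a semi-simple $k_0$-subgroup, then the restriction of $\sL^2([\G^{sc}])$ to $\mathsf J(k)$ is weakly contained in $\sL^2([\mathsf J])$.
\end{enumerate}
\end{thm}

Statement (3) applies also to $\sL^2([\G'])$. Indeed, as a representation of $\G^{sc}(k)$, this space is a direct integral of subrepresentations of $\G'(k)$-conjugates of $\sL^2([\G^{sc}])$. These conjugates are all equivalent, by weak approximation.

If $\G'_k\simeq\PGL_n(\cD)$ for a central division algebra $\cD$ over $k$, let $e$ be the index of $\cD$. Otherwise put $e=1$.

\begin{lem}\label{lem:roots}
There is an absolute constant $C_1\ge1$ such that, for isotropic $\G'_k$ and a suitable $\cS$, one has $M(t)\le\prod_{\al\in\cS}|\al(t)|^{C_1e}$ on $T^+$.
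\end{lem}

\begin{proof}
For $\PGL_n(\cD)$ let $x_1\ge\dots\ge x_n$ be the logarithmic coordinates of $t$. Since $ne=r+1$,
$$
\log|2\rho(t)|=e^2\sum_{i<i'}(x_i-x_{i'})\le e(r+1)\sum_{i\le n/2}(x_i-x_{n+1-i}).
$$
We take the roots in the last sum. For the other groups with $r\le8$ we take the highest root.

The remaining groups are isogenous to isometry groups of forms over $k$, a quadratic extension or a quaternion algebra. The standard module $W$ has $\dim_kW\le4r$. Its nonzero weights are $\pm x_1,\dots,\pm x_m$, where $m$ is the $k$-rank, and they have multiplicity at most $4$. The Lie algebra lies in $\End_k(W)$, so $\log|2\rho(t)|\le32r\sum|x_i|$. For $m=1$ take the highest root. For $m\ge2$ take the roots $x_{2i-1}+x_{2i}$, $i\le m/2$. On the positive chamber their sum is at least $\frac13\sum|x_i|$, because $x_1\ge\dots\ge x_{m-1}\ge|x_m|$, and $x_m$ can be negative only if $m=r>8$.
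\end{proof}

The factor $e$ will be recovered from a subgroup. In rank one this subgroup must be global, as in Clozel's proof of property $(\tau)$ \cite{Cl}.

\begin{lem}\label{lem:sl2}
Suppose that $k$ is non-archimedean and $\G'_k\simeq\PGL_2(\cD)$, with $e\ge3$. Let $k'\subset\cD$ be an unramified extension of $k$ of degree $e$. Then $\G^{sc}$ contains a $k_0$-subgroup $\mathsf J$, a restriction of scalars of a form of $\SL_2$, with $\mathsf J(k)$ conjugate to $\SL_2(k')$ under $\G'(k)$.
\end{lem}

\begin{proof}
Write $\G^{sc}={\rm SU}(\mathcal A,\sigma)$. Here $\mathcal A$ has degree $2e$ over a quadratic \'etale $k_0$-algebra $k_1$, and $\sigma$ is a unitary involution. Let $\Sigma$ be a finite set of places of $k_0$ containing the infinite places, all places where $\G'$ is not quasi-split and, if $k_1$ is a field, an inert place. The given place lies in $\Sigma$ and splits in $k_1$.

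By weak approximation choose a tower $k_0\subset k_2\subset k_3$, of degrees $e$ and $2$, with the following behavior on $\Sigma$:
\begin{itemize}
\item places that do not split in $k_1$ split completely in $k_3$;
\item finite places that split in $k_1$ are inert in $k_3$;
\item infinite places that split in $k_1$ become complex in $k_3$.
\end{itemize}
If $k_1$ is a field, then so is $k_1\otimes k_3$.

The algebra $k_3$ embeds everywhere locally into the $\sigma$-symmetric elements of $\mathcal A$. At a non-split place in $\Sigma$, diagonalize the hermitian form. At a split place, $k_3$ splits the local algebra. At a non-split place outside $\Sigma$ we need the hyperbolic form. It is given by the trace form $\operatorname{Tr}(y\bar y'/p'(z))$ on $k_1\otimes k_3$, where $z$ generates $k_3$ and has minimal polynomial $p$. Indeed, $1,z,\dots,z^{e-1}$ span a totally isotropic subspace.

For fields of maximal degree, such embeddings satisfy the local-global principle. This is \cite[Theorem 4.1]{PR} if $k_1$ is a field, and the Albert--Brauer--Hasse--Noether theorem otherwise. The centralizer of $k_2$ in $\mathcal A$ is then a quaternion algebra over $k_1\otimes k_2$ with a unitary involution. Let $\mathsf J$ be its special unitary group, regarded over $k_0$. Since $k_2\otimes k\simeq k'$, the last assertion follows from the Skolem--Noether theorem.
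\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Put $c_0=1/(50C_1)$. We show that at each place one of the following holds:
\begin{enumerate}
\item[(a)] $\xi\ll M^{-2c_0}$;
\item[(b)] $M^{c_0}\le H_\partial^{1/4}$, and either the place lies above $S$ or $\G'_k$ is the unramified group ${\rm PGU}_3$.
\end{enumerate}
Above $S$, the integral is then bounded, by (H2). Outside $S$, (H3) gives the bound $1+O(q^{-1-c_0/r})$ in case (a). In case (b) it gives $1+O(q^{-3/2})$, because the values of $H_\partial$ are powers of $q^2$.

Anisotropic groups satisfy (b). Suppose that $\G'_k$ is isotropic and $e\le2$. In $k$-rank at least $2$, (a) follows from \eqref{eq:oh} and Lemma~\ref{lem:roots}. In $k$-rank $1$ the lemma gives $M\le H_\partial^{12C_1}$, since the coefficients of a root are at most $6$. Then (b) holds, except for $\PGL_2$ outside $S$, where Theorem~\ref{thm:inputs}(2) gives (a).

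Finally let $\G'_k\simeq\PGL_n(\cD)$ with $n\ge2$ and $e\ge3$. The place is finite and lies above $S$, so only finitely many local groups occur. Restrict $\sL^2_0$ to $\SL_n(k')$, with $k'\subset\cD$ unramified of degree $e$. There are no fixed vectors, by the Howe--Moore theorem. Hence \eqref{eq:oh} holds for this restriction: by Theorem~\ref{thm:inputs}(1) if $n\ge3$, and by Lemma~\ref{lem:sl2} and Theorem~\ref{thm:inputs}(2),(3) if $n=2$. Up to a factor from a finite set, $t\omega$ comes from a dominant diagonal element of $\SL_n(k)$. Since $|\cdot|_{k'}=|\cdot|_k^e$ on $k$, Lemma~\ref{lem:roots} gives (a).
\end{proof}

\section{Height zeta functions}\label{sect:zeta}

\subsection{Uniform continuation}
Put $Z_K(s)=\sum_{x\in\G(K)}H(x)^{-s}$.

\begin{prop}\label{prop:zeta}
The function $(s-a)^{b(K)}Z_K(s)$ is holomorphic for $\Re(s)>a-\delta$, and is $\ll(1+|s|)^{O(1)}$ for $a-\delta<\Re(s)<a+1$. If $\G_K$ is simple, the coefficients of the polar part of $Z_K$ at $a$ are $\ll\fd_K^{-(\dim\G-\rk\G)/2+\eps}$.
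\end{prop}

\begin{proof}
The series converges for $\Re(s)>a$, by \eqref{eq:vol} and the disjointness of the sets $xV$. As in \cite[\S3]{STT}, we use a parametrix. For an elliptic element $\mathsf D$ of high order in the enveloping algebra, the Dirac measure at the archimedean identity equals $\mathsf D*\phi_1+\phi_2$, with $\phi_1,\phi_2$ continuous and supported in $V_\infty$ (cf.\ \cite[Lemma 4.1]{Ar}).

Apply this on both sides of $H^{-s}$. By \eqref{eq:unfold}, $Z_K(s)$ is a sum of four terms $\langle\sR(f_s)\varphi_2^\sharp,\varphi_1^\sharp\rangle$. The $\varphi_i$ are bounded and supported in $V$, and $f_s$ is an archimedean derivative of $H^{-s}$. By (H1) and (H2), the component of $f_s$ above $S$ is a holomorphic $\sL^1$-valued function on $\Re(s)>a-\delta$, of norm $\ll(1+|s|)^{O(1)}$ in the strip.

Decompose
$$
\sL^2([\G])=\bigoplus_I\bigoplus_\chi\Big(\chi\otimes\bigotimes_{j\notin I}\sL^2_0([\G_j])\Big),
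$$
where $\chi=(\chi_j)$ runs over the automorphic characters of $\G_I$. The $(I,\chi)$-component of $\varphi_i^\sharp$ vanishes unless all $\chi_j\in\fX_j$, and its squared norm is $\ll\vol([\G_I])^{-1}$.

On this summand, the component of $f_s$ away from $S$ acts as the scalar $\prod_{j\in I}\mathcal J_j(s,\chi_j)$ times a series of Hecke operators on the remaining factors. For $\Re(s)>a-\delta$, on $\G_j(K_w)$ with $w\nmid S$, we have $|H^{-s}|\le H_0^{-1}M_j^{c_0}$. By Proposition~\ref{prop:gap}, the series converges absolutely in operator norm in this half-plane, and its sum is $O(1)$.

By Lemma~\ref{lem:char}(2), $\mathcal J_j(s,\chi_j)$ continues to the half-plane. Its only possible pole is at $a$, of order at most the number of critical orbits in $\G_j$. With this pole removed it is $\ll\fd_K^{O(\delta)}(1+|s|)^{O(1)}$, by the convexity bound for Hecke $L$-functions. Summation over $\chi$ produces the factor $\prod_{j\in I}A_j$, which absorbs the powers of $\fd_K$ when $\delta$ is small.

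If $\G_K$ is simple, only characters contribute to the pole. Cauchy's formula on a circle of sufficiently small radius about $a$ gives the last assertion.
\end{proof}

The constants in this proof depend on $H$ only through the bounds and the invariance group in (H1). The proof applies equally to each $\G_I$, with the same $a$ and with $b(K)$ replaced by the number of critical orbits in $\G_I$.

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
A Dirichlet series with nonnegative coefficients and the properties in Proposition~\ref{prop:zeta} has counting function
$$
\operatorname{res}_{s=a}\big(Z_K(s)B^s/s\big)+O(B^{a-\delta})
$$
(see \cite[Appendix A]{CT}). One shifts the contour in Perron's formula for a Riesz mean of high order and then takes differences. The constants therefore depend only on the bounds for the series. The degree of $P_K$ is given by \eqref{eq:stt}.
\end{proof}

\subsection{Closed subsets}
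Put $\mathbf G_j=\Res_{K/F}(\G_j)_K$. Over $\bar F$ this is a product of $d$ conjugates of $\G_j$, so it makes sense to speak of hypersurfaces of degree bounded independently of $K$.

\begin{lem}\label{lem:sparse}
If $W\subset\G_j(K)=\mathbf G_j(F)$ lies in a hypersurface of bounded degree, then $\sum_{x\in W}H_0(x)^{-1+\delta}\ll1$.
\end{lem}

\begin{proof}
We work on $\G_j$. Fix an infinite place $v$ of $F$ and put $K_v=K\otimes_FF_v$. Replace $V_\infty$ by the ball of small radius $\eta$, and let $\varphi$ be the characteristic function of the new $V$, divided by its volume.

The set $W$ lies in a real algebraic subset of bounded degree and positive codimension of the compact manifold $X_j(K_v)$. On this manifold $H_0^{-1}dg$ is comparable with a smooth measure. The projection $W_\eta$ of $VWV$ lies within distance $O(\eta)$ of that subset, so it has measure $O(\eta)$ by \cite{Wo}.

Let $f$ be the characteristic function of the set of $g$ with $g_v\in W_\eta$ and $H_0(g)\le C_2B$, for a large constant $C_2$. By \eqref{eq:unfold},
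$$
\#\{x\in W\mid H_0(x)\le B\}\le\langle\sR(f)\varphi^\sharp,\varphi^\sharp\rangle.
$$
The characters contribute at most $A_j\int f\ll\eta B^{1+\eps}$. The function $f$ is bi-$U_w$-invariant for $w\nmid v$, and $f\ll B^{1-\delta}H_0^{-1+\delta}$. By Proposition~\ref{prop:gap}, $\sL^2_0$ contributes at most
$$
\|\varphi\|_2^2\int f(g)\prod_{w\nmid v}\xi_{j,w}(g_w)\,dg\ll\eta^{-O(1)}B^{1-\delta}.
$$
Take for $\eta$ a small negative power of $B$, and sum over dyadic $B$.
\end{proof}

For a proper closed subset $Y\subset\Sym^d\G$, let $N_K(Y,B)$ be the number of $x\in\G(K)$ with $[x]\notin Y$ and $H(x)\le B$.

\begin{prop}\label{prop:closed}
We have $N_K(Y,B)=B^aP_{K,Y}(\log B)+O(B^{a-\delta})$, where $P_{K,Y}$ has degree $b(K)-1$. If every $\G_j$ has a critical root, its leading coefficient is $c_K$. If $\G_K$ is simple, then $P_{K,Y}=P_K$.
\end{prop}

\begin{proof}
The condition $[x]\notin Y$ has a constructible characteristic function $\psi$ on $\prod_j\mathbf G_j$. Let $\mathsf E_j$ be the operator replacing a constructible function by its generic value along each fiber in the direction $\mathbf G_j$. These operators are commuting idempotents. Write
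$$
\psi=\sum_I\psi_I,\qquad\psi_I=\prod_{j\in I}\mathsf E_j\prod_{j\notin I}(1-\mathsf E_j)\,\psi.
$$
Over $\bar F$ the $\psi_I$ belong to a finite list independent of $K$. The function $\psi_I$ depends only on $x'=(x_j)_{j\notin I}$. On each fiber in a direction $j\notin I$, it is supported in a hypersurface of bounded degree. Apply Lemma~\ref{lem:sparse} to the coordinate of $x'$ of largest height, and \eqref{eq:vol} to the other coordinates. This gives
$$
\sum_{x'}|\psi_I(x')|\,H_0(x')^{-1+\delta}\ll1.
$$
The Dirichlet series of $N_K(Y,B)$ is
$$
\sum_I\sum_{x'}\psi_I(x')\sum_{x\in\G_I(K)}H(x,x')^{-s}.
$$
The heights $H(\cdot,x')/H_\la(x')$ on $\G_I$ satisfy (H1) uniformly in $x'$. So the first assertion of Proposition~\ref{prop:zeta} holds for this series, and the asymptotic formula follows as before.

For the full index set $I$ we have $\psi_I=1$. If every factor has a critical root, all other terms have poles of order less than $b(K)$. If $\G_K$ is simple, the only other term is holomorphic. In general, fix rational coordinates in the factors without critical roots so that $\psi$ does not vanish identically on the fiber. This is possible because rational points are Zariski dense. The preceding argument, applied to that fiber, shows that $P_{K,Y}$ has degree at least $b(K)-1$.
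\end{proof}

\part{Geometry and algebraic points}

\section{Heights and discriminants}\label{sect:disc}

Silverman's inequality \cite{Si} bounds the discriminant of $F(x)$ by a power of the height of $x$. For general points we obtain a much stronger inequality from a section that vanishes to high order on the diagonals.

\begin{lem}\label{lem:section}
Put $R=\rk\G_I$ and $\mu=\sum_{j\in I}2\rho_j/r_j$. Suppose that $d'\le2^R$. For $N$ large and divisible enough, the bundle $\mathcal O(N\mu)^{\boxtimes d'}$ on $X_I^{d'}$ has a nonzero section over $F'$ that vanishes to order at least $RN/100$ along every diagonal $x_i=x_{i'}$.
\end{lem}

\begin{proof}
The conditions are linear and defined over $F'$, so we may work over $\bar F$. Consider first a simple group of dimension $n$ and rank $r$. Let $W(N)$ be the space of sections of $\mathcal O(2N\rho)$, regarded as functions on the group.

By \cite{DP}, $W(N)$ contains the matrix coefficients of each irreducible representation whose highest weight lies in the root lattice and has all fundamental coordinates in $[N,2N]$. There are at least $(1+o(1))N^r/(r+1)$ such representations. By Weyl's formula each has dimension at least $N^{(n-r)/2}$. Thus
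$$
\dim W(N)\ge(1+o(1))N^n/(r+1),\qquad\dim W(2N)\sim2^n\dim W(N),
$$
the second relation because $2\rho$ is ample.

An element $f\in W(N)^{\otimes2}$ vanishes to order $J$ on the diagonal if $(u\otimes1)f$ restricts to zero there for all $u$ of order less than $J$ in the enveloping algebra. These restrictions lie in $W(2N)$. Take $J=\lceil nN/50\rceil$. For large $N$, the codimension of the space of such $f$, divided by $\dim W(N)^{\otimes2}$, is at most
$$
(1+o(1))\frac{(r+1)(2n/50)^n}{n!}\le4^{-n}\le64^{-r}.
$$

In general, the space of sections of $\mathcal O(N\mu)$ is $W=\bigotimes_iW_i$, with $W_i=W_i(N/r_i)$ and $i$ running over the geometric simple factors. Choose a basis of the subspace of $W_i^{\otimes2}$ just described, and complete it by vectors that we call bad. Since $n_i\ge r_i^2$, the vectors that are not bad vanish to order at least $r_iN/50$.

Consider the product basis of $W^{\otimes2}$. The proportion of its members whose bad factors have total rank at least $R/2$ is at most $2^R64^{-R/2}=4^{-R}$. All other members vanish to order at least $RN/100$. So each diagonal imposes at most $4^{-R}\dim W^{\otimes d'}$ conditions on $W^{\otimes d'}$. The lemma follows, as $\binom{d'}2<4^R$.
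\end{proof}

\begin{prop}\label{prop:lower}
There is a proper closed subset $Y\subset\Sym^d\G$, containing the non-reduced cycles, such that for all $K\in\cF_d$, all $I$ and all $x\in\G(K)$ with $[x]\notin Y$,
\begin{equation}\label{eq:lower}
M_I(x)\gg\fd_K^{(\rk\G_I-\log_2d)/200}.
\end{equation}
\end{prop}

\begin{proof}
Since $M_I\ge1$, we may assume that $R=\rk\G_I\ge\log_2d$. For each of the finitely many such pairs $(F',I)$ choose a section $f$ as in Lemma~\ref{lem:section}, with $d'=[K:F']$. Take the union in $\G^d$ of the diagonals, of the zero loci of these sections evaluated on any $d'$ distinct coordinates, and of their Galois conjugates. Let $Y$ be its image.

Let $x_1,\dots,x_{d'}$ be the conjugates over $F'$ of the $\G_I$-component of $x$. Then $f(x_1,\dots,x_{d'})\ne0$. Put $J=\lceil RN/100\rceil$. Let $v$ be a place of $F'$, extended in any way to $\bar F$. Suppose that $v$ lies outside a fixed finite set, so that $X_I$ has a smooth projective model at $v$ on which $f$ is integral. We claim that
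\begin{equation}\label{eq:local}
\|f(x_1,\dots,x_{d'})\|_v\le|\operatorname{disc}(K/F')|_v^{J/2}.
\end{equation}

Let $\mathfrak o$ be the ring of integers in the completed maximal unramified extension of $F'_v$. Then $\mathcal O_K\otimes_{\mathcal O_{F'}}\mathfrak o$ is a product of rings $\mathfrak o[\pi]$, where $\pi$ is a root of an Eisenstein polynomial. Our point gives an $\mathfrak o[\pi]$-point of the model. By smoothness, it lifts to an $\mathfrak o[[z]]$-point. The $x_i$ belonging to this factor are obtained by substituting the conjugates $\pi_i$ of $\pi$ for $z$.

Pull $f$ back along these formal curves, one for each $i$, and trivialize the line bundle. We obtain an element of $\mathfrak o[[z_1,\dots,z_{d'}]]$. Suppose that $i$ and $i'$ belong to the same factor. After inverting the residue characteristic, this element is divisible by $(z_i-z_{i'})^J$. By unique factorization, it is divisible in $\mathfrak o[[z_1,\dots,z_{d'}]]$ by the product of all these powers. The product of the corresponding $(\pi_i-\pi_{i'})^2$ generates the discriminant. This proves \eqref{eq:local}.

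At the remaining places $\|f\|_v$ is bounded, and so is the local discriminant. The product formula now gives $M_I(x)^N\gg\fd_K^{J/2}$, which implies \eqref{eq:lower}.
\end{proof}

\begin{prop}\label{prop:upper}
For this $Y$ and $c=c_0/200$,
$$
N_K(Y,B)\ll B^{a+\eps}\,\fd_K^{-c(\rk\G-\log_2d)}.
$$
\end{prop}

\begin{proof}
Let $f(g)=H_0(g)^{-1-\eps}$ if $g$ satisfies all the inequalities \eqref{eq:lower}, with a sufficiently small constant, and $f(g)=0$ otherwise. This function is bi-$U$-invariant. Let $\varphi$ be the characteristic function of $V$. Use \eqref{eq:unfold}, and separate the characters from $\sL^2_0$ in each simple factor. We get
$$
\sum_{[x]\notin Y}H_0(x)^{-1-\eps}\ll\langle\sR(f)\varphi^\sharp,\varphi^\sharp\rangle\ll\int f(g)\prod_j\Big(A_j+\prod_w\xi_{j,w}(g_{j,w})\Big)\,dg.
$$
Expand the product, and consider the term that has the second summand exactly for $j\in I$. On the support of $f$,
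$$
1\ll M_I(g)^{c_0}\,\fd_K^{-c(\rk\G_I-\log_2d)}.
$$
Insert this factor and drop the support condition. The integral over $\G_I$ is bounded by Proposition~\ref{prop:gap}, and the integral over the other factors by \eqref{eq:vol}. Finally, $A_j\ll\fd_K^{-c\rk\G_j}$ for $j\notin I$, by Lemma~\ref{lem:char}. So the sum is $\ll\fd_K^{-c(\rk\G-\log_2d)}$. The proposition follows, since $H_0\ll H^a$.
\end{proof}

\section{Geometry of numbers}\label{sect:boxes}

Here $d\ge2$. Counting fields by the successive minima of ideals is an idea of Schmidt and Gao (\cite{Sc1}, \cite{Ga}; see also \cite{Wi}). We need the refinement in part (3) of Proposition~\ref{prop:boxes} to reach the last admissible degree.

A \emph{box} in $K$ is a family $\fb=(t_w)$, with $t_w\in|K_w^\times|_w$ equal to $1$ for almost all $w$. Its \emph{points} are the $z\in K$ with $|z|_w\le t_w$ for all $w$. Let $h(\fb)$ be their number, and put
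$$
|\fb|=\prod_wt_w,\qquad\tau(\fb)=|\fb|/h(\fb).
$$
We call $|\fb|$ the norm of the box. The box is \emph{primitive} if the ratios of its points generate $K$ over $F$.

Two boxes are \emph{close} if, after scaling one by an element of $K^\times$, they agree at the finite places and agree up to a factor $2$ at each infinite place. Fix a maximal set $\fB_K$ of boxes, no two of which are close. Prescribing a box up to scaling, and up to bounded factors at infinity, leaves $O(1)$ members of $\fB_K$.

We shall repeatedly use three uniform bounds:
\begin{itemize}
\item there are $O(Z^\eps)$ integral ideals of norm $Z$;
\item up to factors $2$ at infinity, there are $O(Z^{1+\eps})$ boxes of norm at most $Z$ with all $t_w\ge1$;
\item an element of $K^\times$ is determined, up to $O(1)$ choices, by its ideal and the dyadic sizes of its conjugates.
\end{itemize}
We also use Schmidt's bound \cite{Sc2}
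\begin{equation}\label{eq:schmidt}
\#\{K\in\cF_d\mid\fd_K\le T\}\ll T^{(d+2)/4}.
\end{equation}

\begin{prop}\label{prop:boxes}
Let $B,T\ge1$. Consider the primitive boxes $\fb\in\fB_K$ with $|\fb|\le B$ and $\tau(\fb)\le T$.
\begin{enumerate}
\item For each $K$ there are $O(TB^\eps)$ of them, and there are none unless $\fd_K\ll T^{4d}$.
\item Their total number, over all $K\in\cF_d$, is $O(T^{d+1}B^\eps)$.
\item If $d\ge3$ and $0<\eta\le1/2$, all but $O(T^{d+1-\eta}B^\eps)$ of them satisfy $h(\fb)\ll T^{2\eta}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Successive minima.} Let $\fb(\mu)$ be the box of norm $\mu^d$ obtained by dilating the archimedean part of $\fb$ by a real scalar. Write $\fb=\fb(R)$. Let $\mu_i$ be the least $\mu$ for which $\fb(\mu)$ has $i$ points linearly independent over $F$, and let $z_1,\dots,z_d$ be independent points realizing these minima. The product formula gives $\mu_1\ge1$.

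Multiplication by a fixed integral basis of $F$ changes sizes by bounded factors. So the ordinary successive minima of $\fb$ are comparable with the numbers $(\mu_i/R)^{1/[F:\Q]}$, each repeated $[F:\Q]$ times. The standard count of lattice points and Minkowski's second theorem give
\begin{equation}\label{eq:minima}
h(\fb)\asymp\prod_i\max(1,R/\mu_i),\quad\tau(\fb)\asymp\prod_i\min(R,\mu_i),\quad\prod_i\mu_i\asymp\fd_K^{1/2}.
\end{equation}
In particular, in a field of bounded degree, a box of norm $Z\ge1$ has $O(Z)$ points.

Scale the box so that $z_1=1$. Let $l$ be the least index with $K=F(z_1,\dots,z_l)$. Primitivity gives $\mu_l\le R$. Put
$$
K'=F(z_1,\dots,z_{l-1}),\qquad d'=[K':F],\qquad e=[K:K']\ge2.
$$
Then $l-1\le d'\le d/2$, and therefore
\begin{equation}\label{eq:tau}
(\mu_1\mu_l)^{d/2}\le\mu_1^{l-1}\mu_l^{d-l+1}\ll T.
\end{equation}

\emph{Proof of (1).} A combination of $z_1,\dots,z_l$ with bounded integer coefficients generates $K$. Its height relative to $K$ is $\ll\mu_l^d\ll T^2$. A field of degree $d$ with a generator of relative height $Z$ has discriminant $\ll Z^{2d-2}$ \cite{Si}. Hence $\fd_K\ll T^{4d}$.

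Now restrict to a dyadic range $|\fb|\asymp Z$. Each box has $\gg Z/T$ nonzero points $z$. The pair $(\fb,z)$ gives the box $(t_w/|z|_w)$, whose components are all at least $1$. Up to factors $2$ at infinity there are $O(Z^{1+\eps})$ such boxes, and each comes from $O(1)$ pairs. This proves (1).

\emph{Proof of (2).} First fix $K'$ and the dyadic sizes of $\mu_1$ and $\mu_l$. Write $\fb(\mu_1)=(t_w)$. All $t_w\ge1$, because $z_1=1$. Define a box in $K'$ by $t'_u=\prod_{w\mid u}t_w$. Up to factors $2$ at infinity, it has $O(\mu_1^dB^\eps)$ possible values.

The $j$-th elementary symmetric function of the conjugates of $z_l$ over $K'$ is a point of an archimedean dilate of $(t'_u)$, of norm $\asymp\mu_1^d(\mu_l/\mu_1)^{jd'}$. These $e$ functions determine $K=K'(z_l)$ up to $O(1)$ choices. Then $(t'_u)$ determines $(t_w)$, and hence $\fb$, up to $O(B^\eps)$ choices. So the number of pairs $(K,\fb)$ is
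\begin{equation}\label{eq:count}
\ll B^\eps\prod_{j=0}^e\mu_1^d(\mu_l/\mu_1)^{jd'}=B^\eps(\mu_1\mu_l)^{d(e+1)/2}\ll B^\eps T^{e+1}.
\end{equation}
This settles the case $K'=F$.

Suppose that $d'>1$, and let $l'$ be the least index with $K'=F(z_1,\dots,z_{l'})$. Then $l'-1\le d'/2$, so
$$
T\gg\mu_{l'}^{d-d'/2}\ge\mu_{l'}^{3d'/2}.
$$
Hence $K'$ has a generator of relative height $\ll\mu_{l'}^{d'}\ll T^{2/3}$. The number of fields of degree $d'$ with a generator of relative height at most $Z$ is $O(Z^{2d'-2})$. For $d'\ge3$ this holds because there are $O(Z^{d'+1})$ minimal polynomials. For $d'=2$ it follows from $\fd_{K'}\ll Z^2$ and \eqref{eq:schmidt}. Since
$$
e+1+\tfrac43(d'-1)=d+1-(e-\tfrac43)(d'-1)\le d+\tfrac13,
$$
there are $O(T^{d+1/3}B^\eps)$ boxes with $K'\ne F$. This proves (2).

\emph{Proof of (3).} By the last bound we may assume that $K'=F$, that is, $l=2$. Put $\eta'=\eta/(d+1)$. By \eqref{eq:count} we may also assume that $(\mu_1\mu_2)^{d/2}\ge T^{1-\eta'}$. Let $\mu=\min(R,\mu_d)\ge\mu_2$. Then $T\gg\mu_1\mu_2^{d-2}\mu$, whence, as $d\ge3$,
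$$
T^{\eta'}\gg(\mu_2/\mu_1)^{d/2-1}(\mu/\mu_2)\ge(\mu/\mu_1)^{1/2}.
$$
If $\mu=R$, then $h(\fb)\ll(R/\mu_1)^d\ll T^{2\eta}$. If $\mu=\mu_d$, then $\fd_K\ll T^2$ by \eqref{eq:minima}. By \eqref{eq:schmidt} and (1), the latter case accounts for $O(T^{(d+4)/2}B^\eps)$ boxes, and $(d+4)/2\le d+1/2$.
\end{proof}

\section{Classical groups}\label{sect:classical}

In this section $\G\subset\PGL_n$ is one of the groups of Theorem~\ref{thm:sharp}. The symplectic and quadratic forms are taken anti-diagonal. We use the maximum norm on $K_w^n$ at finite places. At infinite places we use a hermitian norm for which $U_w$ acts by isometries, squared if $w$ is complex. Matrices carry the operator norm. For a nonzero vector or matrix over $K$ put $H_1=\prod_w\|\cdot\|_w$; this depends only on its projective class.

On $\G(K)$, $H_1$ is the height attached to the first fundamental weight $\omega_1$. We have
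\begin{equation}\label{eq:compare}
H_0(x)\gg\begin{cases}(H_1(x)H_1(x^{-1}))^n&\text{for }\PGL_n,\\ H_1(x)^{\nu+1}\asymp H_1(x^{-1})^{\nu+1}&\text{otherwise.}\end{cases}
\end{equation}
For $\PGL_n$ this holds because $H_{\partial,w}(g)=\|g\|_w\|g^{-1}\|_w$ and all $\kappa_\al\ge n-1$. In the other cases, the coefficient of a simple root $\al$ in $\omega_1$ is either $1$, and then $\kappa_\al\ge\nu$, or $1/2$, and then $\kappa_\al\ge\nu/2$.

Let $v(x)$ be the projective class of the first column of $x$, and $v'(x)$ that of the first row of $x^{-1}$.

\begin{lem}\label{lem:fibers}
Consider the points $x\in\G(K)$ with $H_0(x)\le B$.
\begin{enumerate}
\item In the symplectic and orthogonal cases, the number of those with given $v(x)=v$ is $\ll B^{1+\eps}H_1(v)^{-\nu}$.
\item For $\PGL_n$, $n\ge3$, the number of those with given $v(x)=v$ and $v'(x)=v'$ is $\ll B^{1+\eps}(H_1(v)H_1(v'))^{-n}$.
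\end{enumerate}
\end{lem}

\begin{proof}
(1) The point $v$ lies on $\mathbb P^{n-1}$, respectively on the invariant quadric. This variety has anticanonical bundle $\mathcal O(\nu)$, and $U_w$ is transitive on its $K_w$-points. Put $\Theta(g)=\prod_w\|g_w^{-1}v\|_w|\det g_w|_w^{1/n}$. The change of variables formula for the $U_w$-invariant probability measures gives
$$
\int_U\Theta(ug)^{-\nu}\,du=H_1(v)^{-\nu}.
$$
The sets $xV$ are disjoint, and on them $\Theta\ll1$ and $H_0\ll B$. So the number of $x$ is $\ll\int_{H_0\ll B}\Theta(g)^{-\nu}\,dg$. Average over $U$ and use \eqref{eq:vol}.

(2) Let $p_0=\operatorname{diag}(1,0,\dots,0)$, with centralizer $\mathsf Z\simeq\GL_{n-1}$ in $\G$. The pair $(v,v')$ determines the idempotent $p=xp_0x^{-1}$, and $H_1(p)=H_1(v)H_1(v')\ll B$. The points in question lie in one coset $x_1\mathsf Z(K)$. By the disjointness of translates of $V$, their number is $\ll\vol(\mathcal E)$, where
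$$
\mathcal E=\{z\in\mathsf Z(\A_K)\mid H_0(x_1z)\ll B\}
$$
and the integral points have volume $1$ at every finite place.

The variety $\G/\mathsf Z$ of idempotents of rank one fibers over $\mathbb P^{n-1}$, by taking the image. A fiber is an affine space of dimension $n-1$, with a coordinate $y$ such that $\|p\|_w\asymp\max(1,\|y\|_w)$. The invariant measure is the product of the $U_w$-invariant measure on the base and the Haar measure in $y$. The group $U_w$ is transitive on the level sets of $\|p\|_w$. So at a finite place the orbit $U_w\cdot p$ has measure $1$ if $\|p\|_w=1$, and at least $\frac12\|p\|_w^{n-1}$ otherwise.

Let $U'$ be obtained from $U$ by replacing its archimedean part with a large compact neighborhood. At an infinite place, this neighborhood can also multiply $y$ by any scalar in $[1,2]$. Hence $U'\cdot p$ has measure $\gg H_1(p)^{n-1-\eps}$. Integrating over the fibers of $\G\to\G/\mathsf Z$, we find
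$$
\vol(U'x_1\mathcal E)\gg H_1(p)^{n-1-\eps}\vol(\mathcal E).
$$

Every $g\in U'x_1\mathcal E$ satisfies $H_0(g)\ll B$ and $H_{\partial,w}(g)\ge\|gp_0g^{-1}\|_w\gg\|p\|_w$, with constant $1$ at the finite places. By (H2), the integral of $H_{0,w}^{-1-\eps}$ over the set defined by the second condition is $O(\|p\|_w^{-1})$. We use this at the infinite places and where $\|p\|_w>1$, and \eqref{eq:vol} elsewhere. It gives $\vol(U'x_1\mathcal E)\ll B^{1+\eps}H_1(p)^{-1+\eps}$. The two bounds prove (2).
\end{proof}

\begin{lem}\label{lem:position}
Given $\eps>0$, there is a finite set $\Gamma\subset\G(\Q)$ with the following property. If $x\in\G(K)$ and $H_0(x)\le B$, with $B\ge2$, then some $y\in x\Gamma$ satisfies
$$
H_1(v(y))\gg B^{-\eps}H_1(y),\qquad H_1(v'(y))\gg B^{-\eps}H_1(y^{-1}),
$$
and no coordinate of $v(y)$ vanishes.
\end{lem}

\begin{proof}
By Zariski density, choose $\Gamma$ with more than $2n/\eps+n^2$ elements, so that any $n$ of the $v(\gamma)$, and any $n$ of the $v'(\gamma)$, are linearly independent. For $v=v(\gamma)$ the ratio $\|x\|_w\|v\|_w/\|xv\|_w$ lies between $1$ and $\|x\|_w\|x^{-1}\|_w$. By independence, it is at most $c_w$ for all but $n-1$ of the $\gamma$, where the constants $c_w\ge1$ satisfy $\prod_wc_w\ll1$.

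By \eqref{eq:compare}, the product of these ratios over all $w$ and $\gamma$ is $\ll B^{n-1}$. So, with a suitable constant, the first inequality fails for at most $n/\eps$ elements $\gamma$. The same holds for the second. Each coordinate of $v(x\gamma)$ vanishes for at most $n-1$ elements $\gamma$.
\end{proof}

\begin{prop}\label{prop:tail}
Let $d\ge2$, and let $\mathcal N(B,T_0)$ be the number of points $x$ of degree $d$ with $H_0(x)\le B$, relative to $F(x)$, and $\fd_{F(x)}\ge T_0$. If $d<\nu$, then $\mathcal N(B,T_0)\ll B^{1+\eps}T_0^{-\eta}$ for some $\eta>0$ independent of $\eps$. If $d\ge\nu$, then $\mathcal N(B,1)\ll B^{(d+2)/(\nu+1)+\eps}$.
\end{prop}

\begin{proof}
Translation by $\Gamma$ preserves $K=F(x)$ and changes heights by bounded factors. So it suffices to count the $x$ that themselves satisfy the conclusion of Lemma~\ref{lem:position}.

The entries of a suitable matrix representing $x$ are points of a box $\fb\in\fB_K$ with $|\fb|\asymp H_1(x)$. This box is primitive. In the symplectic and orthogonal cases we attach $x$ to it. For $\PGL_n$ there is also such a box for $x^{-1}$, and we attach $x$ to whichever of the two has the smaller $\tau$.

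Let $n(\fb)$ be the number of points attached to $\fb$, and write $h=h(\fb)$, $\tau=\tau(\fb)$. If $n(\fb)>0$, we claim that
\begin{equation}\label{eq:three}
\tau^{\nu+1}\ll B,\qquad n(\fb)\le2h^{n^2},\qquad n(\fb)\ll B^{1+\eps}\tau^{-\nu}.
\end{equation}
The first inequality follows from \eqref{eq:compare} and $\tau\le|\fb|$. The second follows by counting matrices. We check the third case by case.

For $\PGSp_n$ there are at most $h^n$ choices of $v(x)$. Each has height $\gg B^{-\eps}|\fb|$, and Lemma~\ref{lem:fibers}(1) applies.

For $\PGO_n^+$ the middle $n-2$ coordinates of the first column determine the product $v_1v_n\ne0$. Then $|v_1v_n|_w/t_w\le|v_1|_w\le t_w$ for all $w$, which leaves $O(B^\eps)$ values of $v_1$ by the divisor bound. So there are $O(h^{n-2}B^\eps)$ choices of $v(x)$, and the same lemma applies.

For $\PGL_n$, $n\ge3$, fix the other box $\fb'$. By Lemma~\ref{lem:fibers}(2), the pair of boxes accounts for $\ll B^{1+\eps}(\tau\,\tau(\fb'))^{-n}$ points. By Proposition~\ref{prop:boxes}(1), the sum over all $\fb'$ with $\tau(\fb')\ge\tau$ is $\ll B^{1+\eps}\tau^{1-2n}$.

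For $\PGL_2$ we have $H_0\asymp H_1^4$. This gives the stronger bound $n(\fb)\ll h^4\ll B\tau^{-4}$.

Now sum over all $K$ and all boxes in a dyadic range $\tau\asymp T$. By Proposition~\ref{prop:boxes}(2), the total is $\ll B^{1+\eps}T^{d+1-\nu}$. Since $T\ll B^{1/(\nu+1)}$, this proves the assertion for $d\ge\nu$.

If $d\le\nu-2$, the total is $\ll B^{1+\eps}T^{-1}$. The same holds for $\PGL_2$ and $d=2$, by the stronger bound. In the remaining case $d=\nu-1\ge3$, we apply Proposition~\ref{prop:boxes}(3) with $\eta=1/(4n^2)$. By the third inequality in \eqref{eq:three}, the exceptional boxes contribute $\ll B^{1+\eps}T^{-\eta}$. By the first two, the other boxes contribute
$$
\ll B^\eps T^{d+1+2\eta n^2}=B^\eps T^{\nu+1/2}\ll B^{1+\eps}T^{-1/2}.
$$
Finally, $\fd_K\ge T_0$ forces $T\gg T_0^{1/(4d)}$, by Proposition~\ref{prop:boxes}(1).
\end{proof}

\section{Manin's conjecture in degree $d$}\label{sect:manin}

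Let $\beta\ge1$ be such that $\#\{K\in\cF_d\mid\fd_K\le T\}\ll T^\beta$. One may take $\beta=1$ for $d\le2$. For $d\ge3$ one may take $\beta=1.487(\log d)^2$, by the theorem of Lemke Oliver and Thorne \cite{LOT} in the form \cite[Theorem 1.8]{LO}, which holds over every number field.

\begin{lem}\label{lem:sum}
Let $Y\subset\Sym^d\G$ be a proper closed subset containing the non-reduced cycles. Suppose that, for some $\eta>0$ and all $\eps>0$,
$$
\sum_{\fd_K\ge T}N_K(Y,B)\ll B^{a+\eps}T^{-\eta}.
$$
Then $P=\sum_{K\in\cF_d}P_{K,Y}$ converges absolutely, coefficient by coefficient, and \eqref{eq:main} holds.
\end{lem}

\begin{proof}
For $x\in\G(K)$, the cycle $[x]$ is reduced exactly when $F(x)=K$. Hence $N_d(Y,B)=\sum_KN_K(Y,B)$. By Proposition~\ref{prop:closed},
$$
\sum_{T\le\fd_K<2T}|P_{K,Y}(\log B)|\ll B^\eps T^{-\eta}+T^\beta B^{-\delta}.
$$
Put $B=(2T)^k$ for $\rk\G$ consecutive integers $k\ge(\beta+\eta)/\delta$. The right side is then $\ll T^{-\eta/2}$. By Lagrange interpolation, the same bound holds for the sum of the absolute values of all coefficients of these $P_{K,Y}$. So the series converges.

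Apply Proposition~\ref{prop:closed} for $\fd_K<T$ and the hypothesis for $\fd_K\ge T$. We obtain
$$
N_d(Y,B)-B^aP(\log B)\ll T^\beta B^{a-\delta}+B^{a+\eps}T^{-\eta/2}.
$$
Take $T=B^{\delta/(2\beta)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $d=1$ is contained in Theorem~\ref{thm:unif}. For $d\ge2$ take $Y$ from Proposition~\ref{prop:lower}. By Proposition~\ref{prop:upper}, Lemma~\ref{lem:sum} applies as soon as
$$
c(\rk\G-\log_2d)\ge\beta+1.
$$
Since $c$ is absolute, this follows from $\rk\G\ge C(\log d)^2$ with an absolute constant $C$.

Each $P_{K,Y}$ has degree $b(K)-1$ and a positive leading coefficient, so $P$ has degree $b-1$. If $L=-K_X$ or $\G$ is $F$-simple, every geometric simple factor has a critical root. The leading coefficient is then given by Proposition~\ref{prop:closed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $Y$ be the locus of non-reduced cycles. Then $N_d(Y,B)=N_d(\emptyset,B)$, and $P_{K,Y}=P_K$ by Proposition~\ref{prop:closed}. For $2\le d<\nu$, Proposition~\ref{prop:tail} and the inequality $H_0\ll H^a$ verify the hypothesis of Lemma~\ref{lem:sum}. The case $d=1$ is again contained in Theorem~\ref{thm:unif}.

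Now let $\G$ be $\PGL_n$ or $\PGSp_n$, let $L=-K_X$ and let $d\ge\nu$. The upper bound is in Proposition~\ref{prop:tail}. For the lower bound, consider the highest root subgroup $x(z)=1+zE_{1n}$. Up to bounded factors at the infinite places, $x(z)$ has singular values $(m_w,1,\dots,1,m_w^{-1})$ at $w$, where $m_w=\max(1,|z|_w)$. Hence $H_K(x(z))\asymp H_1(1:z)^{\nu+1}$.

There are $\asymp Z^{d+1}$ numbers $z$ of degree $d$ over $F$ and relative height at most $Z$ \cite{MV}. A single field contains $O(Z^{2+\eps})$ of them: there are $O(Z^{1+\eps})$ choices for the box $(m_w)$, and each has $O(Z)$ points. So for small $\eta>0$, the fields with $\fd_K>B^\eta$ contribute $\gg B^{(d+1)/(\nu+1)}$ to $N_d(\emptyset,B)$. This proves the lower bound, and it contradicts \eqref{eq:main} when $d>\nu$.

Finally let $d=\nu$, and suppose that $P=\sum P_K$ converges. We claim that
$$
\sum_{\fd_K>B^\eta}P_K(\log B)\to0.
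$$
For $\PGL_2$ this is clear, since the $P_K$ are constants. For the other groups $(\dim\G-\rk\G)/2>(d+2)/4$, and the claim follows from Proposition~\ref{prop:zeta} and \eqref{eq:schmidt}. By Proposition~\ref{prop:closed}, for small $\eta$ the fields with $\fd_K\le B^\eta$ therefore contribute $BP(\log B)+o(B)$. The other fields contribute $\gg B$. Thus $N_d(\emptyset,B)-BP(\log B)\gg B$, and \eqref{eq:main} fails for this $P$.
\end{proof}

\end{document}
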